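# The non-abelian Hodge locus of a one-parameter family is algebraic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Deligne asked whether only finitely many integral local systems of given rank underlie a polarized variation of Hodge structure on some fibre of an algebraic family. Simpson conjectured that the corresponding non-abelian Hodge locus is algebraic. We prove both statements for families over a curve, in every rank and fibre dimension, with no hypothesis on the monodromy. Over a base of any dimension we prove algebraicity in codimension one.

## 1. Introduction

Call $\rho:\pi_1(Y)\to GL_n(\mathbb Z)$ a *Hodge representation* if $\rho\otimes\mathbb C$ underlies a polarized complex variation of Hodge structure (VHS). Fix $n$. Let $S$ be a smooth connected quasi-projective variety. Let $\mathcal Y\to S$ be a smooth quasi-projective morphism with connected fibres $Y_s$, which is a topological fibre bundle.

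**Deligne's question** [De87, Question 3.13]. Up to conjugacy and the action of $\pi_1(S)$, are only finitely many representations Hodge on some fibre?

For projective $\mathcal Y\to S$, the Hodge representations of the fibres form a subset $NL$ of the relative moduli space $M_{dR}(\mathcal Y/S)$ of flat bundles. The associated Higgs bundles give a map $NL\to M_{Dol}(\mathcal Y/S)$.

**Simpson's conjecture** [Si97, Conjecture 12.3]. The locus $NL$ is an algebraic variety, and its maps to $M_{dR}$ and $M_{Dol}$ are algebraic.

This is the non-abelian analogue of the Cattani–Deligne–Kaplan theorem [CDK].

### Previous results

Deligne [De87] proved finiteness for a single variety. Simpson [Si97, Theorem 12.1] proved that $NL$ is closed analytic and proper over $S$, and that both maps are holomorphic. This settles the conjecture when $S$ is projective.

The best general result is due to Engel and Tayou [ET]. They proved both statements, over any base, for representations whose algebraic monodromy group is $\mathbb Q$-anisotropic. This hypothesis excludes nontrivial unipotent monodromy, and they leave the isotropic case open. To my knowledge that case was open even over a curve. For a local characterization of the locus see [HSYZ], and for real local systems of rank two see [R2].

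### New results

**Theorem A.** If $\dim S=1$, the answer to Deligne's question is yes.

**Theorem B.** If $\dim S=1$ and $\mathcal Y\to S$ is projective, Simpson's conjecture holds. The locus $NL$ is the disjoint union of a finite set and a finite étale cover of $S$.

Thus, outside finitely many fibres of such a family, every Hodge representation of rank $n$ has finite orbit under $\pi_1(S)$.

For a projective family over any base, $NL$ is locally a finite union of sets $Z_\chi\times\{\chi\}$. Here $\chi$ is a character, and $Z_\chi$ is the closed analytic set of points at which $\chi$ is Hodge. Let $Z\subset S$ be the union of those $Z_\chi$ that are nowhere dense.

**Theorem C.** For a projective family over a base of any dimension, $Z$ has finitely many irreducible components of codimension one, and they are algebraic.

I do not prove the full conjecture when $\dim S\ge2$. The method requires the necks of a degenerating curve to have comparable lengths, and this can fail at corners of the boundary of $S$.

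### Method

The strategy resembles that of Daskalopoulos and Wentworth [DW]. They control flat connections on a pinching surface in two parts: the holonomy on the components, and the gluing parameters across the necks. Their estimates are uniform in the pinching parameter. They rest on a Łojasiewicz-type inequality and on a Laurent expansion in the neck, where only the residue term is dangerous. They must exclude *accidentally reducible* representations, meaning those that become reducible on a component.

We also treat components and necks separately, but accidental reducibility is our main case. Integrality fixes the semisimplification on each component, so the remaining data lie in a fixed finite-dimensional algebra. Uniform neck estimates bound its elements by powers of the neck length, and the exponents are weights of a mixed Hodge structure (§4). A Łojasiewicz inequality transfers the Hodge filtration to the matrix coefficients (§5). The trace across the necks then behaves like a Hodge class, which forces it to be bounded (§6).

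The use of integer traces is Deligne's, and the reduction to degenerating curves is as in [ET]. Approximate Hodge classes come from [CDK]. The mixed Hodge structures in §3 are modelled on those of Hain [Ha].

## 2. Preliminaries

A VHS is a flat bundle $(V,D)$ with a smooth decomposition $\bigoplus V^p$ and a flat Hermitian form $Q$. The decomposition is $Q$-orthogonal, and $(-1)^pQ>0$ on $V^p$. The bundles $F^p=\bigoplus_{q\ge p}V^q$ are holomorphic and satisfy $DF^p\subset F^{p-1}\otimes\Omega^1$. We regard $V$ as having weight zero. After shifting direct summands, we may assume $0\le p<\operatorname{rk}V$.

Write $D=\nabla+\Psi$, where $\nabla$ is unitary and $\Psi$ is self-adjoint for the Hodge metric. This metric is harmonic: $\nabla^*\Psi=0$. A nonzero flat section $w$ satisfies $\nabla w=-\Psi w$. Hence, on a Riemann surface,
$$|d\log|w||\le|\Psi|,\qquad \Delta\log|w|=2\,|(\Psi w)^\perp|^2/|w|^2, \tag{2.1}$$
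where $\perp$ denotes the component orthogonal to $w$.

Let $C=\bar C\setminus\Sigma$ be a punctured compact curve, and $E$ a local system with unipotent local monodromy. Its canonical extension $\bar E$ has degree zero, and $E\mapsto\bar E$ is exact [De70]. Near a puncture with coordinate $z=e^{2\pi i\zeta}$ and monodromy logarithm $N$, it is framed by the sections $e^{\zeta N}v$ with $v$ flat. This identifies its fibre at the puncture with the space of multivalued flat sections.

We use the following facts. In (F2)–(F5), variations live on $C$ and have unipotent local monodromy.

**(F1)** A VHS of rank $n$ on a disc satisfies $|\Psi|\le C_n$ in the Poincaré metric [Si90, §2], [SS].

**(F2)** Every VHS is a sum $\bigoplus\sigma_a\otimes M_a$ with $M_a$ constant. The $\sigma_a$ are irreducible local systems, each carrying a VHS that is unique up to shift [De87, §1].

**(F3)** The $F^p$ extend to subbundles of $\bar V$. At a puncture they form a mixed Hodge structure with the monodromy weight filtration $W$. On vertical strips, a flat section in $W_l\setminus W_{l-1}$ has norm comparable to $(\operatorname{Im}\zeta)^{l/2}$. Any splitting of $W$ is orthogonal up to bounded factors [Sch], [SS].

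**(F4)** For irreducible $\sigma$, the logarithmic Higgs bundle $\operatorname{gr}_F\bar\sigma$ is stable of degree zero and determines $\sigma$ [Si90].

**(F5)** The group $H^1(C,V)$ has a mixed Hodge structure in which $F^p$ is the image of $\mathbb H^1(F^p\to F^{p-1}\otimes\Omega^1(\log\Sigma))$. The residue map to $\bigoplus_{e\in\Sigma}(\operatorname{coker}N_e)(-1)$ is a morphism, and its kernel is pure of weight one [Zu, §§7, 13, 14]. A complex $V$ is treated as a summand of the real variation obtained by adding its conjugate.

**(F6)** For a finitely generated group, characters of rank $n$ are determined by their values on a fixed finite set of elements [Pr].

### The local theorem

Take finitely many curves $C_v=\bar C_v\setminus\Sigma_v$. Around the points $e\in\Sigma_v$, called *ends*, choose disjoint unit discs with coordinates $e^{2\pi i\zeta_e}$, where $\zeta_e=x+iy$. Deform $C_v$ to $C_v(s)$ by Beltrami differentials $\sum s_j\mu_j$ supported outside the discs.

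Pair some of the ends, $e\leftrightarrow\bar e$, and choose $\tau_e=\tau_{\bar e}$ in the upper half-plane. Remove $\{y\ge\operatorname{Im}\tau_e\}$ from each paired end, and glue by
$$\zeta_e+\zeta_{\bar e}=\tau_e .$$
Assume that the resulting surface $X(s,\tau)$ is connected. The parameter space is simply connected, so these surfaces have a common fundamental group $\Pi$. Such plumbing families give local charts for the moduli of stable pointed curves [Wo, §2].

**Theorem D.** Fix $\kappa\ge1$. Suppose that $s_\nu\to0$, $L_\nu\to\infty$, and
$$|\operatorname{Re}\tau_{e,\nu}|\le\kappa,\qquad L_\nu\le\operatorname{Im}\tau_{e,\nu}\le\kappa L_\nu .$$
Let $\rho_\nu$ be Hodge representations of rank $n$ on $X(s_\nu,\tau_\nu)$. Then, along a subsequence, they all have the same character $\chi$.

If moreover $\tau_{e,\nu}=m_e\xi_\nu+O(1)$ with positive integers $m_e$, then $\chi$ has finite orbit under the Dehn multitwist with exponents $m_e$.

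Sections 3–6 prove this theorem. We pass to subsequences freely and usually omit $\nu$. Constants in $\lesssim$ and $\asymp$ are independent of $\nu$. A quantity is *negligible* if it is $O(e^{-cL})$ for some $c>0$.

## 3. The components

### 3.1 Unipotent monodromy

Put $\ell=\operatorname{Im}\tau_e$ on a paired end, and $\ell=L$ on an unpaired end. Applying (F1) to discs in the $\zeta$-plane gives
$$|\Psi|\lesssim1/y\qquad(1\le y\le7\ell/8). \tag{3.1}$$
So the monodromy $T$ around the end has singular values $e^{O(1/y)}$ in the Hodge metric at height $y$. Its eigenvalues therefore have modulus $e^{O(1/L)}$. Its characteristic polynomial is integral, so Kronecker's theorem shows that $T$ is quasi-unipotent for large $\nu$.

Let $\Pi'$ be the intersection of the kernels of all homomorphisms $\Pi\to GL_n(\mathbb Z/3)$. The corresponding finite covers again form a plumbing family, with parameters $\tau_e/k_e$ for some positive integers $k_e$. A power of the multitwist lifts to a multitwist.

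Only finitely many characters of $\Pi$ have a given restriction to $\Pi'$. Indeed, the eigenvalues of $\rho(\gamma^k)$ leave finitely many choices for those of $\rho(\gamma)$, and (F6) applies. So we may replace $\Pi$ by $\Pi'$. A quasi-unipotent integer matrix congruent to $1$ modulo $3$ is unipotent. Thus **all end monodromies may be assumed unipotent**.

Let $e^{a_j}$ be the singular values of $T$, so that $\sum a_j=0$. Unitary triangularization gives $|T-1|_{HS}^2=\sum e^{2a_j}-n\lesssim y^{-2}$. Hence $N=\log T$ satisfies
$$|N|_\zeta\lesssim1/y\qquad(1\le y\le7\ell/8), \tag{3.2}$$
where $|\cdot|_\zeta$ is the Hodge norm at $\zeta$.

### 3.2 The limit on a component

Until §6, fix one component $C=C_v$ with base point $o$ and fundamental group $\pi$. Write $\rho$ for the restricted representation, in an orthonormal basis adapted to the Hodge decomposition at $o$. We may assume that the Hodge numbers are constant.

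By (F1), the period maps are locally uniformly Lipschitz, and they agree at $o$. So they subconverge smoothly on compact sets to a VHS $(\sigma,F_\infty)$ on $C$, and $\rho\to\sigma$. Traces are integers, so by (F6), **$\rho$ and $\sigma$ have the same character** for large $\nu$.

If there are no necks, this proves Theorem D. Otherwise every component has an end, and $\pi$ is free.

Let $\sigma_a$ be the distinct irreducible summands of $\sigma$, with the variations given by (F2). They are the composition factors of $\rho$. Put
$$J=\ker(\mathbb Q[\pi]\to\operatorname{End}\sigma),\qquad R=\mathbb Q[\pi]/J^{n+1}.$$
The representation $\sigma$ is the complexification of a semisimple rational representation. Hence $R$ is finite-dimensional, its radical is the image of $J$ (still written $J$), and $(R/J)_{\mathbb C}=\bigoplus\operatorname{End}\sigma_a$. Every representation with the character of $\sigma$ factors through $R$. For fixed $r\in R$, the matrices $\rho(r)$ are bounded.

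Fix a path from $o$ to each end. This identifies the flat sections on the end with the fibre at $o$. The monodromy logarithm becomes an element $N_e\in R$, normalized by $F(\zeta+1)=e^{\rho(N_e)}F(\zeta)$.

### 3.3 Weights

Put $H_{ab}=H^1(C,\operatorname{Hom}(\sigma_a,\sigma_b))=\operatorname{Ext}^1_\pi(\sigma_a,\sigma_b)$. There is a standard identification
$$T_1:=(J/J^2)_{\mathbb C}=\bigoplus\sigma_b\otimes H_{ab}^*\otimes\sigma_a^* .$$
Under it, $J$ acts on an extension of $\sigma_a$ by $\sigma_b$ by contraction with the extension class. The $m$-th tensor power of $T_1$ over $T_0=(R/J)_{\mathbb C}$ is
$$T_m=\bigoplus\sigma_{a_m}\otimes H^*_{a_{m-1}a_m}\otimes\cdots\otimes H^*_{a_0a_1}\otimes\sigma_{a_0}^* .$$
It surjects onto $(J^m/J^{m+1})_{\mathbb C}$.

Given ends $e,e'$, give $\sigma_{a_0}$ its limit mixed Hodge structure at $e$, and $\sigma_{a_m}$ its limit structure at $e'$. Use (F5) on the middle factors. Call the result $T_m(e,e')$.

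This is a real mixed Hodge structure for the real form coming from $R$. Indeed, conjugation permutes the $\sigma_a$ and, by (F2), reverses their Hodge gradings up to shifts. The shifts cancel because each $\sigma_{a_j}$ occurs together with its dual.

We next choose rational elements that represent the weight filtration.

**Lemma 3.1.** For each end $e$ there is an $\mathfrak{sl}_2$-triple $(N^-,h,N^+)$, possibly zero, in a semisimple complement to $J$ in $R$, such that $[h,N^\pm]=\pm2N^\pm$ and
$$N_e=N^-+K,\qquad K=\sum_{k\ge0}K_{e,k}\in J,\qquad[N^+,K]=0,\qquad[h,K_{e,k}]=kK_{e,k}.$$

*Proof.* This is the Slodowy normal form. Choose a Wedderburn complement, let $N^-$ be the component of $N_e$ in it, and apply the Jacobson–Morozov theorem. For every $m\ge1$,
$$J^m=[N^-,J^m]\oplus(J^m\cap\ker\operatorname{ad}N^+).$$
Successive conjugations by elements of $1+J^m$ therefore move $N_e$ into $N^-+(J\cap\ker\operatorname{ad}N^+)$. Conjugate everything back. The weights on $\ker\operatorname{ad}N^+$ are nonnegative. ∎

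Let $\epsilon_{e,l}\in R$ be the spectral idempotent of $h$ for the eigenvalue $l\in\mathbb Z$. A *letter of weight $-1$* is an element of $J$. A *letter of weight $-k-2$* is an element of $RK_{e'',k}R$ for some end $e''$. A *monomial from $e$ to $e'$ of length $m$* is an expression
$$\epsilon_{e',l'}\,b_m\cdots b_1\,r\,\epsilon_{e,l},$$
where $r\in R$ and the $b_j$ are letters. Its *weight* is $l'-l+\sum\operatorname{wt}b_j$. It defines an element of $J^m$ and a compatible element of $T_m$.

**Lemma 3.2.** The span of the monomials of length $m$ and weight at most $w$ contains $W_wT_m(e,e')$.

*Proof.* By (F5), $H_{ab}$ has weights at least one, so $H_{ab}^*=W_{-1}H^*_{ab}$.

Take an extension with class $c\in H_{ab}$, and split it over the semisimple complement chosen at an end $e''$. Then $K$ acts as an element of $\operatorname{Hom}(\sigma_a,\sigma_b)$ which commutes with $N^+$ and represents the residue of $c$ in $\operatorname{coker}\operatorname{ad}N^-$. The residue map is strict for $W$. So, for $k\ge0$, we have $c\in W_{k+1}H_{ab}$ exactly when all the $K_{e'',k'}$ with $k'\ge k$ act by zero, for all ends $e''$.

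Dually, these elements generate the sub-bimodule $\bigoplus\sigma_b\otimes W_{-k-2}H_{ab}^*\otimes\sigma_a^*$ of $T_1$. Finally, the idempotents split the monodromy weight filtrations on the two outer factors of $T_m$. ∎

## 4. Uniform norm estimates

Let $C^L$ be $C(s)$ truncated at $y=L/2$. Choose a Jordan–Hölder flag $V_j$ of the flat bundle on $C^L$. In its orthogonal splitting write $D=D_0+\beta$. Here $D_0$ is the graded flat connection and $\beta$ is strictly upper triangular. The off-diagonal part of $\Psi$ is $(\beta+\beta^*)/2$.

**Lemma 4.1.**

1. $\int_{C^L}|\beta|^2\lesssim1/L$.
2. A flat generator $w$ of $\det V_j$ with $|w|_o=1$ satisfies $|w|\asymp1$ on $C^L$.
3. For fixed $a\in J$, we have $|\rho(a)|_o\lesssim L^{-1/2}$.

*Proof.* Each $\det\sigma_a$ is a VHS of rank one, hence unitary. So $u=\log|w|$ is single-valued. By (2.1), $\Delta u$ is twice the squared norm of the block of $\Psi$ from $V_j$ to $V_j^\perp$. Stokes' theorem and (3.1) give $\int\Delta u\lesssim1/L$. Summing over $j$ proves (1).

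Let $u_e(y)$ be the average of $u$ over the circle at height $y$ in the end $e$. It is convex, and $u_e'(L/2)\le C/L$. Hence $u'_e\le C/L$ throughout. Subharmonicity on the compact part gives $\sum_eu_e'(1)\ge0$. Therefore $|u_e'|\lesssim1/L$ on every end. The oscillation of $u$ on each circle and on the compact part is bounded, which proves (2).

For (3), take a finite graph in the compact part that carries $\pi$. By (1) and Fubini's theorem, a small isotopy moves it to a graph on which $\int|\beta|^2\lesssim1/L$. Along each fixed loop in this graph, the holonomies of $D$ and $D_0$ differ by $O(L^{-1/2})$. The holonomy of $D_0$ kills $J$. ∎

**Proposition 4.2.** On an end $e$, for bounded $x$ and $1\le y\le\ell/2$,
$$|v|_{x+iy}\asymp\|v\|_y:=\sum_ly^{l/2}|\rho(\epsilon_{e,l})v|_o. \tag{4.1}$$
Moreover,
$$|\rho(K_{e,k})|_o\lesssim L^{-1-k/2}. \tag{4.2}$$

*Proof.* We prove both statements for every subquotient $E=V_b/V_a$ of the flag, with its induced metric, by induction on the length of $E$. We omit $\rho$, and also write $\|\cdot\|_y$ for operator norms.

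Both sides of (4.1) change by bounded factors when $x$ changes by a bounded amount or $y$ by a bounded factor. So it suffices to treat one value of $x$ and the range $1\le y\le\delta L$, for a fixed small $\delta>0$.

On any $E$, (4.1) implies (4.2): apply (3.2) at $y=L/2$ and take the component of $h$-weight $k$. In turn, (4.2) gives
$$y\|K\|_y\lesssim y/L. \tag{4.3}$$

*Length one.* Let $E=V_{j+1}/V_j\cong\sigma_a$. Choose an isomorphism $\iota:\sigma_a\to E$ of norm one at $o$. Its inverse is bounded at $o$, because every limit of these maps is a nonzero intertwiner out of an irreducible representation.

Let $w$ generate $\det V_j$. Then $w\wedge\iota$ is a single-valued flat section, on the end, of the VHS $\operatorname{Hom}(\sigma_a,\bigwedge^{1+\operatorname{rk}V_j}V)$. By (2.1), the circle average of $\log|w\wedge\iota|$ is convex, with slope at most $C/L$ for $y\le L/2$. So this function is bounded above. Lemma 4.1(2) now gives $|\iota|\lesssim1$ and $|\det\iota|\asymp1$. The metric of $E$ is therefore comparable to that of $\sigma_a$, and (F3) gives (4.1). This comparison adapts the one in [SS].

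*Inductive step.* Take $0\to E'\to E\to E''\to0$ with $E'$ and $E''$ shorter. Choose a linear splitting $\phi_0:E''\to E$ that is bounded at $o$ and commutes with the triple. One is obtained from the orthogonal splitting at $o$ by projecting onto $\mathfrak{sl}_2$-invariants. That projection is a fixed polynomial in the Casimir operator, so it is bounded.

By Lemma 4.1(1), there is $x\in[0,1]$ with $\int_1^{L/2}|\beta|^2dy\lesssim1/L$. Then $\int_1^{L/2}|\beta|\,dy\lesssim1$. Write the orthogonal splitting at $x+iy$ as $\phi_0+\psi(y)$, where $\psi(y):E''\to E'$. It suffices to prove $\|\psi(y)\|_y\lesssim1$.

The derivative $\psi'$ is a block of $\beta(\partial_y)$. So $\|\psi'(y)\|_y\lesssim|\beta|$ by induction, and $\psi(1)$ is bounded. For $l\le0$ the function $y^{l/2}$ is nonincreasing. Integration therefore bounds the components of nonpositive $h$-weight:
$$\|\psi_{\le0}(y)\|_y\lesssim1 .$$

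For the remaining components we use the monodromy. The off-diagonal block of $N_e$ in the orthogonal splitting is
$$(K\phi_0-\phi_0K)+[N^-,\psi]+(K\psi-\psi K).$$
Its norm is $O(1/y)$ by (3.2). Apply $\operatorname{ad}N^+$, which has norm $O(y)$ and kills the first term. Using (4.3) on $E'$ and $E''$, we obtain
$$\big\|[N^+,[N^-,\psi]]\big\|_y\lesssim1+(y/L)\|\psi\|_y .$$
The operator $\operatorname{ad}N^+\operatorname{ad}N^-$ preserves weights. On positive weights it is diagonalizable, with eigenvalues in a fixed finite set of nonzero integers. Its inverse there is a fixed polynomial in it, and hence is bounded. Thus $\|\psi\|_y\lesssim1+(y/L)\|\psi\|_y$. For small $\delta$ the last term can be absorbed. ∎

For a paired end, call the Hodge norm at $\zeta_e=\tau_e/2$ the *middle norm*. Lemma 4.1(3) and Proposition 4.2 give the following.

**Corollary 4.3.** Let $a$ be a fixed monomial of weight $w$ from a paired end $e$ to a paired end $e'$. Then $\rho(a)$ has norm $O(L^{w/2})$ from the middle norm of $e$ to that of $e'$.

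## 5. The Hodge filtration on matrix coefficients

A *transverse filtration* on a local system $E$ over $C(s)$ is a finite decreasing filtration $G$ of $\bar E$ by coherent subsheaves, such that $DG^p\subset G^{p-1}\otimes\Omega^1(\log\Sigma)$.

### 5.1 Filling in the ends

On an end, $\Phi_e(\zeta)=e^{-\zeta N}F(\zeta)$ is a periodic holomorphic map to a flag variety. Here $N=\rho(N_e)$.

**Lemma 5.1.** There is a fixed $y_1$ such that $\Phi_e$ maps $\{y_1\le y\le5\ell/8\}$ into a bounded part of a fixed affine chart. Split its Laurent series in $z$ as $\Phi^++\Phi^-$, where $\Phi^-$ contains the negative powers. Then $\Phi^-$ and its derivatives are negligible for $y_1\le y\le\ell/2$. On $y=\ell/2$, the difference between $\Phi_e$ and $\Phi^+|_{z=0}$ is negligible.

*Proof.* Put $|v|'_y=|e^{iyN}v|_{iy}$. By (3.1) and (3.2), the logarithmic derivative of this norm is $O(1/y)$. Let $\mu(y)$ be the maximum of $|\partial_\zeta\Phi_e|$ at height $y$, in the metric that $|\cdot|'_y$ induces on the flag variety. The same estimates give $\mu(y)\lesssim1/y$.

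For large $y$, the image of $\{|\operatorname{Im}\zeta-y|\le1\}$ therefore lies close to the centre of a standard affine chart for this metric. In that chart, $\partial_\zeta\Phi_e$ is periodic and holomorphic, with zero constant Fourier coefficient. Since $\sum_{k\ne0}e^{-2\pi|k|}<e^{-1}$, there is a fixed $y_0$ such that
$$\mu(y)\le e^{-1}\max\{\mu(y-1),\mu(y+1)\}\qquad(y_0\le y\le3\ell/4).$$
Iteration gives $\mu(y)\lesssim e^{-y/5}$ for $y\le5\ell/8$.

The norms $|\cdot|'_y$ and $|\cdot|_o$ differ by a factor $O(y^C)$. So $|\partial_\zeta\Phi_e|\lesssim y^Ce^{-y/5}$ in a fixed metric. This proves the first assertion, and Cauchy's estimates give the others. ∎

**Proposition 5.2.** There are parameters $s'$, representations $\rho'$ with the character of $\sigma$, and transverse filtrations $F'$ of $\rho'$ on $C(s')$ by subbundles, such that:

- $s'-s$ and $\rho'-\rho$ are negligible, and $F'\to F_\infty$;
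- at each paired end, the fibre $F'_e$ is at negligible distance from $\Phi_e(\tau_e/2)$.

The representations $\rho'$ need not be integral or polarized.

*Proof.* On each end, cut off $\Phi^-$ between heights $y_1+1$ and $y_1+2$. This extends $F$ to a smooth flag $\tilde F$ over $\bar C$, and $\tilde F\to F_\infty$. Its failure to be holomorphic is negligible. So is its failure to be transverse. Indeed, the transversality defect of $\Phi^+$ is a holomorphic function of $z$ that is negligible on the circle $y=y_1+1$, and the maximum principle applies.

We correct the error by Lyapunov–Schmidt reduction, as in [Sim]. For representations near $\sigma$, use the principal logarithms of the end monodromies to extend the flat bundles over $\bar C$. A partition of unity identifies these extensions with a fixed smooth bundle, analytically in the representation. Consider triples
$$\mathbf x=(\text{parameter},\ \text{representation},\ \text{flag of Sobolev class }H^3)$$
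near $(0,\sigma,F_\infty)$. Holomorphicity, transversality, and the finitely many trace conditions from (F6) form an equation $\Theta(\mathbf x)=0$. In charts, $\Theta$ is a real-analytic map between Hilbert spaces, and it vanishes at $(0,\sigma,F_\infty)$.

The linearization of the holomorphicity equation in the flag variable is a Cauchy–Riemann operator on $\bar C$, so it is Fredholm. Project that equation onto the range of this operator. By the implicit function theorem, the projected equation defines a finite-dimensional analytic manifold $\mathcal M$, and $\operatorname{dist}(\mathbf x,\mathcal M)\lesssim\|\Theta(\mathbf x)\|$.

Łojasiewicz's inequality [BM, §6] bounds the distance to the zero set of a real-analytic function, locally, by a positive power of its absolute value. Applied to $\|\Theta\|^2$ on $\mathcal M$, it gives
$$\operatorname{dist}(\mathbf x,\Theta^{-1}(0))\lesssim\|\Theta(\mathbf x)\|^\alpha$$
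for some $\alpha>0$. Apply this to $(s,\rho,\tilde F)$ and use Lemma 5.1. ∎

### 5.2 Filtrations of maximal degree

For a transverse filtration put $d(G)=\sum_p\deg G^p$. This is a finite sum, unchanged by shifting $G$. For an $R_{\mathbb C}$-module $E$, let $d(E)$ be the sum of the numbers $d(F_{\sigma_a})$ over its composition factors.

**Lemma 5.3.** On $C=C(0)$, every transverse filtration $G$ of $E$ satisfies $d(G)\le d(E)$. Call $G$ *maximal* if equality holds. In that case:

1. The $G^p$ are subbundles. The induced filtrations on flat subquotients are maximal, and forming them commutes with taking fibres.
2. If $E=\bigoplus\sigma_a\otimes M_a$ is semisimple, then $G$ is the sum of the tensor products of the $F_{\sigma_a}$ with constant filtrations on the $M_a$.

*Proof.* The number $d$ is additive for the intersection and image filtrations in a short exact sequence. So it suffices to prove the inequality for $E=\sigma_a$. The subsheaf
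$$\mathcal H_k=\bigoplus_p\operatorname{im}\big(F^p\cap G^{p+k}\to\operatorname{gr}_F^p\big)$$
is preserved by the Higgs field. By (F4), $\deg\mathcal H_k\le0$. Summing over $k$ and using $\deg\bar E=0$ gives
$$0\ge\sum_k\deg\mathcal H_k=d(G)-\sum_pp\deg\operatorname{gr}^p_F=d(G)-d(F).$$

Now let $G$ be maximal. Saturation preserves transversality, and it increases $d$ unless $G$ is already saturated. So the $G^p$ are subbundles. Additivity shows that the induced filtrations on flat subobjects and quotients are maximal. They therefore also consist of subbundles, which proves (1).

Next, $\operatorname{gr}_G\bar E$ is a semistable Higgs bundle. Otherwise its maximal destabilizing subbundle $\bigoplus\mathcal A^p$, which is graded by uniqueness, has positive degree. Following [Si10], let $\tilde G^{p+1}$ be the preimage of $\mathcal A^p$ in $G^p$. Then $\tilde G$ is transverse and $d(\tilde G)>d(G)$, a contradiction.

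For (2), filter $M_a=\operatorname{Hom}_\pi(\sigma_a,E)$ by
$$F^kM_a=\{f:f(F^p)\subset G^{p+k}\text{ for all }p\}.$$
Then $\operatorname{gr}M_a$ injects into the space of Higgs morphisms $\operatorname{gr}\bar\sigma_a\to\operatorname{gr}_G\bar E$. By (F4), the $\operatorname{gr}\bar\sigma_a$ are pairwise non-isomorphic simple objects in the abelian category of semistable Higgs bundles of degree zero. Hence
$$\bigoplus\operatorname{gr}\bar\sigma_a\otimes\operatorname{gr}M_a\to\operatorname{gr}_G\bar E$$
is injective in that category. By rank it is an isomorphism. So the evaluation map is a filtered isomorphism. ∎

**Lemma 5.4.** Let $s_\nu\to0$, and let $E_\nu\to E_\infty$ be a convergent sequence of $R_{\mathbb C}$-modules. Let $G_\nu$ be transverse filtrations of $E_\nu$ on $C(s_\nu)$, with jumps in a fixed interval and $d(G_\nu)\ge d(E_\infty)$. Then, along a subsequence, they consist of subbundles and converge to a maximal filtration. In particular $d(G_\nu)=d(E_\infty)$.

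*Proof.* Degrees of subsheaves of the $\bar E_\nu$ are uniformly bounded above. So the hypothesis bounds every $\deg G^p_\nu$. By properness of the relative Quot space, the $G_\nu$ subconverge to a transverse filtration with the same degrees. By Lemma 5.3 this limit is maximal and consists of subbundles. The latter is an open condition. ∎

### 5.3 Limits of matrix coefficients

Fix ends $e,e'$, and let $E=\mathbb C^n$ carry $\rho'$. Define
$$c_\nu:E\otimes E^*\to R_{\mathbb C}^*,\qquad c_\nu(v\otimes\lambda)(a)=\lambda(\rho'(a)v).$$
Filter $E$ by $F'_e$, and $E^*$ by the dual of $F'_{e'}$. Let $\mathcal C_\nu^p$ be the image of $F^p(E\otimes E^*)$. Pass to a subsequence so that $U_\nu=\operatorname{im}c_\nu$ and the $\mathcal C^p_\nu$ converge in Grassmannians to $U$ and $\mathcal C^p$.

These limits record normalized matrix coefficients, however small the coefficients themselves are. A functional that kills $J^{m+1}$ restricts to $J^m/J^{m+1}$, and so has a *symbol* in $T_m^*$.

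**Proposition 5.5.** If $f\in\mathcal C^p$ kills $J^{m+1}$, then its symbol lies in $F^p\big(T_m(e,e')^*\big)$.

*Proof.* Let $R$ act on $R_{\mathbb C}^*$ by $(af)(b)=f(ba)$. Then $c_\nu$ is a map of local systems, where $E^*$ is constant and carries the constant filtration chosen above. Give $U_\nu$ the image filtration $G_\nu$ on $C(s')$, and give $\mathcal K_\nu=\ker c_\nu$ the intersection filtration. We may assume that $\mathcal K_\nu$ converges to $\mathcal K$.

There are finitely many possible lists of composition factors, and characters converge. So the lists are eventually those of the limits. Using (F2) and $F'\to F_\infty$, we get
$$d(F\cap\bar{\mathcal K}_\nu)+d(G_\nu)=n\,d(F_\infty)=d(\mathcal K)+d(U).$$
Lemma 5.4 shows that the first term is eventually at most $d(\mathcal K)$. Hence $d(G_\nu)\ge d(U)$. By Lemma 5.4 again, the $G_\nu$ converge as subbundles to a maximal filtration $G$ of $U$.

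In particular $G_e^p=\mathcal C^p$. The contraction $E\otimes E^*\to\mathbb C$ preserves the filtrations at $e'$. Passing to the limit gives
$$g(1)=0\qquad\text{for all }g\in G^1_{e'}. \tag{5.1}$$

Let $U_k\subset U$ be the submodule killed by $J^{k+1}$. Each layer $U_k/U_{k-1}=\bigoplus\sigma_a\otimes M_{a,k}$ is semisimple. By Lemma 5.3 it carries a tensor product filtration.

The extension $U_k/U_{k-2}$ of two consecutive layers has local holomorphic filtered splittings $\phi_j$ on $\bar C$. Its class is represented by the Čech–de Rham cocycle $(\phi_j-\phi_{j'},D\phi_j)$, so it lies in $F^0H^1$ by (F5). Equivalently, the extension maps
$$M_{a,k}\to\bigoplus_bH_{ab}\otimes M_{b,k-1}$$
preserve filtrations. Composing them shows that the action
$$T_m(e,e')\otimes(U_m/U_{m-1})_e\to(U_0)_{e'}$$
preserves filtrations.

Now let $f\in G_e^p\cap U_m$ and $a\in F^{1-p}T_m(e,e')$. Then $af\in G^1_{e'}$, so $f(a)=(af)(1)=0$ by (5.1). ∎

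## 6. Traces across the necks: proof of Theorem D

Fix $\gamma\in\Pi$. We show that $\operatorname{tr}\rho_\nu(\gamma)$ is bounded along a subsequence. If $\gamma$ crosses no neck, this follows from §3.2.

Otherwise, let $\gamma$ pass cyclically through components $v_1,\dots,v_r$, with repetitions allowed. It enters the $k$-th through $\bar e_{k-1}$ and leaves through $e_k$. Let $P_k$ be the parallel transport between consecutive base points, along the chosen paths and straight across the neck. Put $B=R_{v_1}\otimes\cdots\otimes R_{v_r}$, and define $t\in B^*$ by
$$t(a_1\otimes\cdots\otimes a_r)=\operatorname{tr}\big(P_r\rho(a_r)\cdots P_1\rho(a_1)\big).$$
On tensor products of group elements, $t$ is the trace of a loop. So $t$ lies in a fixed lattice in $B^*$. It suffices to bound $t$.

Let $\mathsf N_k$ act on $B^*$ by replacing $a_k$ with $N_{e_k}a_k$. These are commuting nilpotent rational operators. Put
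$$\mathsf X=\sum_k\operatorname{Re}\tau_{e_k}\mathsf N_k,\qquad\mathsf Y=\sum_k\operatorname{Im}\tau_{e_k}\mathsf N_k,\qquad u_j=\mathsf Y^je^{\mathsf X+i\mathsf Y}t .$$
Since $t$ is real,
$$u_j=\sum_{q\ge0}\frac{(2i)^q}{q!}\,\bar u_{j+q}. \tag{6.1}$$

**Step 1: weights.** A monomial in $B$ is a tensor product of monomials from $\bar e_{k-1}$ to $e_k$. Lengths and weights add.

Each $P_k$ is an isometry for the middle norms. By Corollary 4.3 and (3.2), a fixed monomial $a$ of weight $w$ satisfies
$$|(\mathsf N^\alpha t)(a)|\lesssim L^{w/2-|\alpha|}$$
for every multi-index $\alpha$. These values are rational numbers with bounded denominators. So they vanish for large $\nu$ when $w<2|\alpha|$. Consequently
$$u_j(a)=0\ \text{ if }w<2j,\qquad u_0(a)=t(a)=O(1)\ \text{ if }w\le0. \tag{6.2}$$

**Step 2: the Hodge filtration.** Write $e=e_k$ and $g_k=P_k\exp(\tau_e\rho(N_e))$. The gluing relation gives $P_k\rho(N_e)P_k^{-1}=-\rho(N_{\bar e})$. Hence
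$$g_k\Phi_e(\tau_e/2)=\Phi_{\bar e}(\tau_e/2).$$
By (3.1), $g_k$ is polynomially bounded in $L$. By Proposition 5.2, a negligible change of $g_k$ gives a matrix $g'_k$ with $g'_kF'_e=F'_{\bar e}$. Transversality shows that $\rho'(N_e)$ lowers $F'_e$ by at most one step.

The functional $u_j$ is a combination, with polynomially bounded coefficients, of the functionals
$$\operatorname{tr}\big(g_r\rho(N_{e_r}^{\alpha_r}a_r)\cdots g_1\rho(N_{e_1}^{\alpha_1}a_1)\big),\qquad|\alpha|=j .$$
Replacing $g_k,\rho$ by $g'_k,\rho'$ changes it negligibly. The tensor $\bigotimes_kg_k'\rho'(N_{e_k})^{\alpha_k}$ has filtration degree at least $-j$. Therefore
$$u_j\text{ is at negligible distance from }\sum_{p_1+\dots+p_r=-j}\mathcal C^{p_1}_\nu\otimes\cdots\otimes\mathcal C_\nu^{p_r}. \tag{6.3}$$

**Step 3: boundedness.** Suppose that $\max_j|u_j|\to\infty$ in a fixed norm on $B^*_{\mathbb C}$. Divide by this maximum and pass to a nonzero limiting tuple $(u_j^\infty)$.

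Let $\mathfrak J$ be the radical of $B$. Let $m$ be the largest integer such that some $u_j^\infty$ is nonzero on $\mathfrak J^m$. The real mixed Hodge structure
$$\mathbf T=\bigoplus_{m_1+\dots+m_r=m}\ \bigotimes_kT_{m_k}(\bar e_{k-1},e_k)$$
surjects onto $(\mathfrak J^m/\mathfrak J^{m+1})_{\mathbb C}$. Let $f_j\in\mathbf T^*$ be the symbol of $u_j^\infty$. The $f_j$ are not all zero, and they satisfy (6.1).

By (6.3) and Proposition 5.5, we have $f_j\in F^{-j}$. To apply that proposition to the tensor product, choose in each factor $U$ a basis adapted to both $\mathcal C^\bullet$ and $U_\bullet$. By (6.2) and Lemma 3.2,
$$f_j\in W_{-2j},\qquad f_0\in W_{-1}.$$

Recall Deligne's bigrading [CKS, §2]:
$$I^{p,q}=F^p\cap W_{p+q}\cap\Big(\bar F^q\cap W_{p+q}+\sum_{k\ge1}\bar F^{q-k}\cap W_{p+q-k-1}\Big),\qquad W_w=\bigoplus_{p+q\le w}I^{p,q}.$$
Equation (6.1) now says that $f_j\in I^{-j,-j}$. Thus $f_0\in I^{0,0}\cap W_{-1}=0$. The conjugate of (6.1) for $j=0$ becomes
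$$\sum_{q\ge1}\frac{(-2i)^q}{q!}f_q=0 .$$
Its terms lie in distinct summands of the bigrading. So every $f_q$ vanishes, a contradiction.

Hence the $u_j$ are bounded. Since $\mathsf X$ is bounded, so are
$$t=e^{-\mathsf X}\sum_j\frac{(-i)^j}{j!}u_j\qquad\text{and}\qquad\mathsf Yt=e^{-\mathsf X}\sum_j\frac{(-i)^j}{j!}u_{j+1}.$$
Apply this to the finitely many elements $\gamma$ given by (F6). Their traces are bounded integers, so the character is constant along a subsequence.

Finally, suppose that $\tau_e=m_e\xi+O(1)$. Now $t$ is constant and $\mathsf Yt$ is bounded, so $\sum_km_{e_k}\mathsf N_kt=0$. The multitwist acts on $t$ by $\exp(\pm\sum_km_{e_k}\mathsf N_k)$, so it fixes $\chi(\gamma)$. Thus $\chi$ is invariant on the cover chosen in §3.1, and the original character has finite orbit. ∎

## 7. Proofs of Theorems A, B and C

### Reduction to curves

In Theorems A and C we may replace $S$ by a dense Zariski open subset or by a finite étale cover. In Theorem A, the finitely many omitted fibres are covered by [De87].

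By the Lefschetz theorem [GM], general linear sections then give a family of smooth curves $X_s\to Y_s$ that are surjective on fundamental groups. A Hodge representation of $Y_s$ is determined by its restriction to $X_s$, which is Hodge. In the projective case, a representation of $\pi_1(Y_s)$ is Hodge if and only if its restriction is [Si92, Corollary 4.3].

Add marked points if necessary. By stable reduction and resolution of singularities, we may assume that the curves extend to a stable pointed family over a smooth projective $\bar S$, and that $\bar S\setminus S$ has simple normal crossings.

Near a smooth point of the boundary, choose coordinates $(q,w)$ in which the boundary is $q=0$. The family is pulled back from a plumbing family. Each $e^{2\pi i\tau_e}$ vanishes exactly on $q=0$, so it is $q^{m_e}$ times a unit. Writing $q=e^{2\pi i\xi}$ with $0\le\operatorname{Re}\xi\le1$, we get $\tau_e=m_e\xi+O(1)$. Theorem D then gives:

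$(*)$ *Over a sufficiently small such neighbourhood, only finitely many Hodge characters occur, and each has finite orbit under the local monodromy.*

Indeed, if finiteness failed in every neighbourhood, a sequence of distinct characters would contradict Theorem D. After shrinking, each remaining character occurs arbitrarily near the boundary point, so the second part of Theorem D applies to it.

### Proof of Theorem A

Finiteness near interior points is the case of Theorem D without necks. Together with $(*)$ and the compactness of $\bar S$, this gives finitely many characters up to $\pi_1(S)$.

Hodge representations are semisimple [De87], so their characters determine them over $\mathbb Q$. By the Jordan–Zassenhaus theorem, each such rational representation contains finitely many isomorphism classes of invariant lattices. ∎

### Proof of Theorem C

We first show that the closure of $Z$ is analytic near a smooth boundary point. By $(*)$, after taking a root of $q$, it suffices to treat $Z_\chi$ for one monodromy-invariant character $\chi$.

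Let $\mathcal X\to\Delta^d$ be the family of compact curves over the polydisc. Over $q\ne0$, its fundamental group is $\pi_1(X_s)\rtimes\mathbb Z$. So the semisimple representation with character $\chi$ extends to the total space there. Take Deligne's extension on a resolution of $\mathcal X$, and push it forward. After shrinking the polydisc, we obtain a coherent sheaf $\mathcal E$ on $\mathcal X$ and an integer $k$ such that
$$q^kD:\mathcal E\to\mathcal E\otimes\omega_{\mathcal X/\Delta^d}.$$

The curvature of the Hodge bundles is bounded by a constant times $|\Psi|^2$. By (F1), the degrees of the Hodge filtrations on the fibres are therefore bounded. So these filtrations lie in a relative flag Quot space of $\mathcal E$ that is proper over $\Delta^d$. Let $\mathcal Q$ be the closed analytic subspace defined by transversality for $q^kD$.

Let $\mathcal Q^+\subset\mathcal Q$ consist of the filtrations over $q\ne0$ that define a VHS. It is open, because the fibres are compact and positivity for a fixed flat Hermitian form is an open condition. Its image is $Z_\chi$.

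Suppose that an irreducible component of $\mathcal Q$ meets $\mathcal Q^+$. Since $Z_\chi$ is closed analytic, the whole part of that component over $q\neq0$ maps into $Z_\chi$. Thus the closure of $Z_\chi$ is the union of the images of these components. It is analytic by Remmert's proper mapping theorem.

The union of the codimension-one components of $Z$ therefore extends to a hypersurface of $\bar S$ outside the singular locus of the boundary. That locus has codimension at least two. By the Remmert–Stein theorem, the hypersurface extends to $\bar S$. By Chow's theorem it is algebraic, and so it has finitely many components. ∎

### Proof of Theorem B

We work over the original curve $S$. By Theorem C, $Z$ is finite. The characters for which $Z_\chi$ has interior continue analytically along every path. By properness they form a finite unramified cover $S'\to S$, which is algebraic by the Riemann existence theorem. Thus $NL$ is the disjoint union of $S'$ and a finite set.

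A connected affine open subset of $S'$ is aspherical with free fundamental group. Over it, the tautological semisimple representation therefore extends to the total space: choose one intertwiner for each free generator. The resulting flat bundle is algebraic [De70]. Hence $S'\to M_{dR}$ is algebraic.

Over the same open subset, consider transverse filtrations by subbundles on the fibres whose graded Higgs bundles are semistable with vanishing rational Chern classes. They are parametrized by countably many schemes of finite type. On each scheme, taking the graded bundle defines a morphism to $M_{Dol}$.

The value of this morphism is the limit of $(V,\lambda D)$ as $\lambda\to0$ in Simpson's separated moduli space of $\lambda$-connections [Si97]. So it does not depend on the filtration, and it equals the Higgs bundle of the VHS.

Every fibre carries such a filtration, namely a Hodge filtration. So one of these schemes dominates the base. The holomorphic map $S'\to M_{Dol}$ therefore has constructible graph over a dense Zariski open subset. It is thus rational, and being holomorphic, it is a morphism. ∎
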